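# Conditional orbital and asymptotic stability of sums of three-dimensional fully localised solitary gravity-capillary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** When surface tension is strong (Bond number $\beta>1/3$), three-dimensional water of finite depth carries small fully localised solitary waves, or *lumps*, in every horizontal direction. We show that a sum of any finite number of lumps with distinct velocities, launched along widely separated non-colliding trajectories, is orbitally stable in the energy space. It is also asymptotically stable: inside a cone $|x|\le Rt$ with prescribed $R<1$, a global perturbed solution converges strongly to a sum of the same number of lumps, and their velocities converge. No symmetry or spatial decay of the perturbation is assumed. As in earlier stability theories for these waves, the results are conditional upon a bound for a higher Sobolev norm.

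The proof has two main ingredients. First, the time-averaged stress tensor of every small-amplitude solution is positive semidefinite up to an error which decays like a power of time. This fact replaces the monotonicity formulae available in one horizontal dimension. Second, the linearisation about a lump has no internal modes.

## 1 Introduction

### 1.1 The hydrodynamic problem

Consider an irrotational perfect fluid occupying $\{(x,y):x\in\mathbb R^2,\ 0<y<1+\eta(x,t)\}$, in units in which the depth and gravity equal one. Let $\Phi$ be the surface value of the velocity potential, $G(\eta)$ the Dirichlet-Neumann operator and $\beta$ the Bond number. The pair $u=(\eta,\Phi)$ satisfies
$$
\eta_t=G(\eta)\Phi,\qquad
\Phi_t=-\eta+\beta\,\mathrm{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac{|\nabla\Phi|^2}2+\frac{(G(\eta)\Phi+\nabla\eta\cdot\nabla\Phi)^2}{2(1+|\nabla\eta|^2)}. \tag{1.1}
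$$
The energy and the horizontal momentum,
$$
E(u)=\int\Big\{\tfrac12\Phi G(\eta)\Phi+\tfrac12\eta^2+\beta\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big\}dx,\qquad P(u)=\int p\,dx,\quad p=\eta\nabla\Phi,
$$
are conserved. We assume throughout that $\beta>1/3$. Linear waves have frequency $\omega(k)=((1+\beta|k|^2)|k|\tanh|k|)^{1/2}$, and their group speed is at least one.

Long waves are modelled by the KP-I equation, which has the lump solution
$$
q=2\partial_1^2\log(3+|x|^2)=4\,\frac{3-x_1^2+x_2^2}{(3+|x|^2)^2},\qquad (1-\partial_1^2+\partial_1^{-2}\partial_2^2)q=3q^2 .
$$
Groves & Sun [8] proved that (1.1) also has fully localised solitary waves. Buffoni, Groves, Sun & Wahlén [4] obtained such waves by minimising the energy at fixed momentum, and deduced that the set of minimisers is conditionally stable. Waves with the profile $q$ were constructed by Gui, Lai, Liu, Wei & Yang [10] and by Groves & Wahlén [9], using the nondegeneracy theorem of Liu & Wei [14]. Their conditional orbital stability was proved in [11].

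We work with the following family. It is constructed afresh in Section 3 because we need it in particular norms.

**Theorem 1.1.** *There are $c_\star<1$ and a smooth family $Q_c=(\eta_c,\Phi_c)$, $c\in\mathbb R^2$, $c_\star<|c|<1$, equivariant under rotations, such that $Q_c(x-ct)$ solves (1.1). For $c=(1-\frac12\varepsilon^2)e_1$,*
$$
\eta_c(x)=-2\varepsilon^2q(\tilde x)+o(\varepsilon^2)\ \text{ uniformly},\qquad \tilde x=(\beta-\tfrac13)^{-1/2}(\varepsilon x_1,\varepsilon^2x_2).
$$

### 1.2 Conditional stability of sums of solitary waves

The results of [4, 11] concern one wave and do not describe its eventual state. Small solutions are expected to resolve into several lumps and radiation. We prove this, inside subsonic cones, near every well-separated configuration of lumps.

Let $\Sigma=\mathbb R^2\times(0,1)$ and
$$
\iota u=(\eta,\nabla\eta,\nabla\Phi^e,\Phi^e_y),\qquad \Phi^e=\frac{\cosh y|D|}{\cosh|D|}\Phi .
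$$
Let $\mathcal X^m$ be the space with norm $\|u\|_m=\|\iota u\|_{H^m(\Sigma)}\sim\|\eta\|_{H^{m+1}}+\|\nabla\Phi\|_{H^{m-1/2}}$. Then $\mathcal X=\mathcal X^0$, with norm $\|\cdot\|$, is the energy space $H^1\times H_\star^{1/2}$ in the notation of [4]. A *solution* is a function in $C([0,T),\mathcal X^3)\cap C^1([0,T),\mathcal X^1)$ which satisfies (1.1); see [2] for the local theory.

**Theorem 1.2.** *Let $c_1^0,\dots,c_N^0\in\mathbb R^2$ be distinct, with $c_\star<|c_j^0|<R<1$. Let $x_1,\dots,x_N\in\mathbb R^2$ satisfy*
$$
x_j+tc_j^0\ne x_k+tc_k^0\qquad(j\neq k,\ t\ge0),
$$
*and let $M>0$. There are $\delta_0,L_0,C,\kappa>0$ with the following property. Suppose that $L\ge L_0$ and that $u$ is a solution on $[0,T)$, $T\le\infty$, with*
$$
\sup_{t<T}\|u(t)\|_3\le M,\qquad \delta:=\Big\|u(0)-\sum_jQ_{c_j^0}(\cdot-Lx_j)\Big\|\le\delta_0 .
$$

*(i) There are $C^1$ curves $X_j$ such that, for all $t<T$,*
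$$
\Big\|u(t)-\sum_jQ_{c_j^0}(\cdot-X_j(t))\Big\|+\sum_j\big(|\dot X_j(t)-c_j^0|+|X_j(0)-Lx_j|\big)\le C(\delta+L^{-\kappa}).
$$

*(ii) If $T=\infty$, the limits $c_j^+=\lim_{t\to\infty}\dot X_j(t)$ exist and*
$$
\lim_{t\to\infty}\Big\|\iota\Big(u(t)-\sum_jQ_{c_j^+}(\cdot-X_j(t))\Big)\Big\|_{L^2(\{|x|\le Rt\}\times(0,1))}=0 .
$$

The lumps may travel in arbitrary directions, and may share a speed or a direction. For $N=1$ the number $L$ plays no role, and (ii) is the asymptotic stability of one lump. If the lines do not collide for any $t\in\mathbb R$, reversibility gives the conclusion in both time directions.

The word *conditional* refers to the bound $M$, which may be large. Hypotheses of this kind are made in [4, 11, 17]. We do not prove global existence, we do not treat collisions, and we do not identify $Q_c$ with the minimisers of [4].

We know of no earlier published result on the stability of several lumps, or on their asymptotic stability, for (1.1). For two-dimensional water, Ming, Rousset & Tzvetkov [18] constructed multi-solitons, and Pego & Sun [19] proved linear asymptotic stability of gravity solitary waves.

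### 1.3 The Lyapunov functional

Martel, Merle & Tsai [15, 16] obtained stability of sums of solitons from localised conserved quantities which are almost monotone. For equations of KdV type, including the Zakharov-Kuznetsov equation [6], monotonicity holds because radiation falls behind the solitons. Here radiation leaves a lump in every direction. Moreover, lumps of arbitrarily small energy exist, so a small perturbation need not disperse.

We use the functional $E-\int\mathbf a(x/t)\cdot p\,dx$. Up to a small correction, $\mathbf a$ is the gradient of a convex function, equals the identity on a disc containing the velocities, and has constant length less than one far away. Such fields go back to Graf's propagation estimate [7]. Momentum multipliers were used for two-dimensional water waves in [3].

The derivative of the functional has an exterior part, which involves the tangential component of the stress tensor. This component has no sign. In Section 4 we show that its time average is nonnegative up to a summable error. The averaged stress is almost divergence-free, so it is locally described by an Airy function. This function is nearly convex outside a small set, and a contact-set argument shows that the small set does not matter. The contact-set technique comes from fully nonlinear elliptic theory [5]. For other uses of divergence-free positive tensors see Serre [20].

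The interior part is a virial form, positive up to compact terms. These terms are small on average because the linearised flow has no eigenvalues (Section 3 and Appendix A). Section 5 combines the two estimates.

Throughout, $\kappa$ denotes a positive exponent which may decrease from line to line.

## 2 The functional-analytic setting

### 2.1 The energy as an integral over a slab

Give $U=(U_1,U_2,U_3,U_4)\in\mathbb R\times\mathbb R^2\times\mathbb R^2\times\mathbb R$ the inner product with $|U|^2=U_1^2+\beta|U_2|^2+|U_3|^2+U_4^2$. The quadratic part of $E$ is then $\frac12\|u\|^2$. We identify $u$ with
$$
z=(1+\beta|D|^2)^{1/2}\eta+i(|D|\tanh|D|)^{1/2}\Phi .
$$
This identifies $\mathcal X^m$ with the real space $H^m(\mathbb R^2,\mathbb C)$, isometrically for $m=0$. Multiplication by a cut-off function always acts on $(\eta,\Phi)$.

Primes denote gradients with respect to the inner product $\langle\cdot,\cdot\rangle$ of $\mathcal X$. Then (1.1) reads $u_t=JE'(u)$, where
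$$
J=-i\omega(D),\qquad \langle J^{-1}f,g\rangle=\int(f_\eta g_\Phi-f_\Phi g_\eta),\qquad P'(u)=\frac{D}{\omega(D)}u,\qquad JP'(u)=-\nabla u .
$$

Flatten the fluid domain by dividing the vertical coordinate by $1+\eta$. Let $\Psi$ be the transformed potential and $U=(\eta,\nabla\eta,\nabla\Psi,\Psi_y)$. Then $E=\int e\,dx$, where $e=\int_0^1F(y,U)\,dy$ and
$$
F=\frac{U_1^2}2+\beta\big(\sqrt{1+|U_2|^2}-1\big)+\frac{1+U_1}2\Big|U_3-\frac{yU_4U_2}{1+U_1}\Big|^2+\frac{U_4^2}{2(1+U_1)} .
$$
Thus $F=\frac12|U|^2+F_3+O(|U|^4)$, with $F_3=\frac12U_1(|U_3|^2-U_4^2)-yU_4U_2\cdot U_3$.

Let $\Pi$ be the orthogonal projection of $L^2(\Sigma)$ onto $\{(0,0,\nabla\psi,\psi_y):\psi\in H^1(\Sigma),\ \psi|_{y=1}=0\}$. Laplace's equation says that $\Pi\nabla F(U)=0$, and $\Pi\iota=0$. Hence, with $W=\iota u$ and $\mathcal N(W)=\nabla F(U)-U$,
$$
U=W-\Pi(\nabla F(U)-U),\qquad E'(u)=u+N(u),\qquad N(u)=\iota^*\mathcal N(\iota u). \tag{2.1}
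$$

### 2.2 Multilinear estimates

Define the uniformly local norms
$$
[W]_m=\sup_x\|W\|_{H^m(B_1(x)\times(0,1))},\qquad [u]=[\iota u]_2 .
$$
The first equation in (2.1) determines $U$ for every $W$ with $[W]_2$ small. Put
$$
r(k)=\frac34+\frac{\beta|k|^2}{2(1+\beta|k|^2)}-\frac{|k|}{2\sinh2|k|}.
$$
Call a density *admissible* if it has the form $d=\int_0^1f(y,U,r(D)U)\,dy$, where $f$ is analytic and vanishes to second order at $U=r(D)U=0$. Write $\mathcal D_\varphi=\int\varphi\,d\,dx$ and $\mathcal D=\mathcal D_1$, regarded as functionals of $W$ or of $u$.

**Lemma 2.1.** *Suppose that $[W]_2$ is small and $n\geq2$.*

*(i) $\;|d^n\mathcal D_\varphi(W)[W_1,\dots,W_n]|\lesssim\|\varphi\|_{C^2}\|W_1\|_{L^2}\|W_2\|_{L^2}\prod_{i\ge3}[W_i]_2$.*

*(ii) Replacing $\varphi$ by $\chi\varphi$, and replacing any one $W_i$ by $\chi W_i$, give results which differ by at most $C\|\nabla\chi\|_{C^2}$ times the right-hand side of (i).*

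*(iii) Suppose that $[W]_4$ is small and that $\rho>0$ is a weight whose derivatives are bounded by small multiples of $\rho$. Then, for $n\geq1$,*
$$
\|\rho\,d^n\mathcal N(W)[W_1,\dots,W_n]\|_{H^4}\lesssim\|\rho W_1\|_{H^4}\prod_{i\ge2}[W_i]_4 .
$$
*The field $x\cdot\nabla$ acts on $\mathcal N$ by the chain rule, up to a map which also vanishes to second order and obeys these bounds.*

**Proof.** The operators $\Pi$ and $r(D)$ are symmetric and commute with translations. They remain bounded on $H^m(\Sigma)$ after conjugation by $e^{a\cdot x}$ with $|a|$ small. For $\Pi$ this follows from the Lax-Milgram lemma, Poincaré's inequality in $y$ and elliptic regularity; the symbol $r$ is bounded and analytic in a strip.

Their blocks between unit columns of $\Sigma$ therefore decay exponentially with the distance between the columns. So both operators are bounded in the weighted and uniformly local norms, and their commutators with $\chi$ are $O(\|\nabla\chi\|_{C^2})$ in $L^2$ and in $[\cdot]_2$. The operator $[x\cdot\nabla,\Pi]$ has the same bounds as $\Pi$, since it arises by differentiating the boundary-value problem with respect to a horizontal dilation.

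Iterating (2.1) gives a power series with a convergent majorant. Each term of the resulting series for $\mathcal D_\varphi$ is a tree whose leaves are the arguments, whose vertices are pointwise products, and whose edges carry $1$, $\Pi$ or $r(D)$. By symmetry of these operators, the tree may be rooted at any leaf. Estimate the path from $W_1$ to $W_2$ in $L^2$, and the side branches in the algebra norm $[\cdot]_2$. This proves (i), and (iii) follows in the same way. Moving $\chi$ along the tree produces one commutator for each edge, which proves (ii). $\square$

We call an application of (ii) *moving a weight*. Lower derivatives are covered by writing, for example, $d\mathcal D_\varphi(W)=\int_0^1d^2\mathcal D_\varphi(\sigma W)[W,\cdot]\,d\sigma$.

The identity
$$
p=\int_0^1(U_1U_3-yU_4U_2)\,dy+\nabla\!\int_0^1yU_1U_4\,dy
$$
shows that $p$ may be treated as admissible, with errors $O(\|\nabla\varphi\|_{C^2})$.

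### 2.3 The stress tensor and the virial functional

**Lemma 2.2.** *The function $\gamma=k\cdot\nabla\omega/\omega$ satisfies $\gamma-1\gtrsim\min(|k|^2,1)$. Consequently $1-|k|/\omega\gtrsim\min(|k|^2,1)$.*

**Proof.** For $k>0$,
$$
\gamma-1=\frac{\beta k^2}{1+\beta k^2}+\frac k{\sinh2k}-\frac12 .
$$
At $\beta=1/3$ this is nonnegative precisely when $(3-k^2)\sinh2k\le6k+2k^3$. The Taylor series of the left-hand side begins with $6k+2k^3$, and all its later nonzero coefficients are negative. Increasing $\beta$ adds a term comparable to $\min(k^2,1)$. Finally, $k\partial_k\log(\omega/k)=\gamma-1$. $\square$

Pairing $(1+\beta|D|^2)^{1/2}(\mathbf a\eta)$ with $(1+\beta|D|^2)^{-1/2}\nabla\Phi$ and using $|k|\le\omega$ gives
$$
\Big|\int\mathbf a\cdot p(u)\Big|\le\Big(\tfrac12\sup_{\operatorname{supp}\eta}|\mathbf a|+C\|\nabla\mathbf a\|_\infty\Big)\|u\|^2 . \tag{2.2}
$$

For a vector field $\mathbf a$ write $\mathbf a\star u=(\mathrm{div}(\mathbf a\eta),\mathbf a\cdot\nabla\Phi)$. Because $\Pi\nabla F(U)=0$, any extension of the second component may be used to compute $\langle E'(u),\mathbf a\star u\rangle$. Choosing $\mathbf a\cdot\nabla\Psi$ and integrating $\mathbf a\cdot\nabla(F(y,U))$ by parts, we obtain
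$$
\langle E'(u),\mathbf a\star u\rangle=\int D\mathbf a:S+\int_\Sigma\eta F_{U_2}\cdot\nabla\,\mathrm{div}\,\mathbf a . \tag{2.3}
$$
Here, with $U^\flat=(U_1,U_2,0,0)$ and $\phi$ the physical potential,
$$
S=S^++\int_0^1(\nabla F\cdot U^\flat-F)\,dy\;I,\qquad S^+=\int_0^{1+\eta}\nabla_x\phi\otimes\nabla_x\phi\,dy+\frac{\beta\nabla\eta\otimes\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\ge0 .
$$

For $m\in\{1,r\}$ define the *equipartition densities* $g_m=\int_0^1\nabla F\cdot m(D)(U-2U^\flat)\,dy$. Then
$$
S+\tfrac12g_1I=S^++nI,\qquad n=\int_0^1(\tfrac12\nabla F\cdot U-F)\,dy=O\Big(\int_0^1|U|^3dy\Big). \tag{2.4}
$$

Let
$$
\Lambda u=x\star u+(-r(D)\eta,r(D)\Phi).
$$
In the variable $z$ this is $\Lambda=x\cdot\nabla+1+\frac12\gamma(D)=\omega^{1/2}(x\cdot\nabla+1)\omega^{-1/2}$. Hence
$$
e^{\sigma\Lambda}J=Je^{-\sigma\Lambda^*},\qquad P(e^{\sigma\Lambda}u)=e^\sigma P(u). \tag{2.5}
$$
The density $\mathfrak v=\operatorname{tr}S+g_r$ is admissible. By (2.3), its integral $\mathcal V$ satisfies
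$$
\mathcal V(u)=\langle E'(u),\Lambda u\rangle\quad\text{if }\Lambda u\in\mathcal X,\qquad\mathcal V''(0)=\gamma(D). \tag{2.6}
$$

## 3 Solitary waves

We use two facts about $\mathcal H=1-\partial_1^2+\partial_1^{-2}\partial_2^2-6q$, due to Liu & Wei [14, Theorems 1, 2]:

- every smooth solution of $\partial_1^2\mathcal H\zeta=0$ which tends to zero at infinity is a linear combination of $\partial_1q$ and $\partial_2q$;
- $\mathcal H$ has exactly one negative eigenvalue.

Solutions in $L^2$ belong to $H^\infty$ by bootstrapping, so the first statement applies to them.

Differentiating the family $aq(\sqrt a\,x_1,ax_2)$ at $a=1$ gives $\langle\mathcal H^{-1}q,q\rangle=-\frac14\|q\|_{L^2}^2<0$. Therefore
$$
\langle\mathcal H\zeta,\zeta\rangle>0\qquad\text{for } 0\ne\zeta\perp q,\partial_1q,\partial_2q . \tag{3.1}
$$

### 3.1 Construction

Let $c=(1-\frac12\varepsilon^2)e_1$, and let $\tilde k$ be dual to $\tilde x$. In the proofs of this section, $L^2$- and $H^4$-norms use the measure $d\tilde x$, while derivatives and the norms $[\cdot]_m$ still refer to $x$. Limits as $\varepsilon\to0$ are taken for functions of $\tilde x$.

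The equation $E'(Q)=c\cdot P'(Q)$ reads $h(D)Q+N(Q)=0$, where $h=1-c\cdot k/\omega$. By Lemma 2.2,
$$
h\sim\varepsilon^2+|k|^2+(\arg k)^2\quad(|k|\le1),\qquad h\sim1\quad(|k|\ge1).
$$
So $m_\varepsilon=\varepsilon^{-2}h$ satisfies $m_\varepsilon\gtrsim1+\min(|\tilde k|,\varepsilon^{-2})$. It converges almost everywhere to
$$
m_0=\tfrac12(1+\tilde k_1^2+\tilde k_2^2/\tilde k_1^2)\quad(\tilde k_1>0),\qquad m_0=\infty\quad(\tilde k_1<0).
$$
On functions with spectrum in $\{\tilde k_1>0\}$, the operator $\iota$ converges strongly to $z\mapsto\mathbf e\operatorname{Re}z$, where $\mathbf e=(1,0,e_1,0)$.

Suppose that $V_\varepsilon\to V$ uniformly, where $V$ is continuous and vanishes at infinity. Then
$$
V_\varepsilon\,\iota\,m_\varepsilon^{-1/2}\to V\mathbf e\operatorname{Re}m_0^{-1/2}\quad\text{in operator norm on }L^2, \tag{3.2}
$$
and the limit is compact. Indeed, large $\tilde x$ and large $\tilde k$ contribute little, and the rest converges in Hilbert-Schmidt norm.

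Let $\rho=\langle\tilde x_1\rangle^{1/4}+\langle\tilde x_2\rangle^{1/4}$. Let $\mathcal G$ be the space of functions with $G(-x)=\overline{G(x)}$, normed by
$$
\|G\|_{\mathcal G}=\|\rho G\|_{H^4}+\|\rho\,x\cdot\nabla G\|_{H^4}.
$$
The symbols of $m_\varepsilon^{-1}$, $(k\cdot\nabla h)/h$, $k/\omega$, $\gamma$, $\iota$ and $\iota^*$, and their images under $k\cdot\nabla$, satisfy Mikhlin's condition in each variable separately, uniformly in $\varepsilon$. They are therefore uniformly bounded with the weights $\rho$ and $\rho^{3/2}$, by the one-dimensional multiplier theorem for $A_2$ weights [13].

We claim that, for $i=0,1$,
$$
\|\rho(x\cdot\nabla)^i\iota m_\varepsilon^{-1}G\|_{H^4}+[\rho^\kappa(x\cdot\nabla)^i\iota m_\varepsilon^{-1}G]_4\lesssim\sum_{l\le i}\|\rho(x\cdot\nabla)^lG\|_{H^4}. \tag{3.3}
$$
Only the second term needs comment. Frequencies $|k|\gtrsim1$ contribute $O(\varepsilon^2\varepsilon^{-3/2})$. For the others, polar coordinates give $\int_{|k|\lesssim1}\langle\tilde k\rangle^{1/4}m_\varepsilon^{-2}\,d\tilde k\lesssim1$. This yields a $C^{1/8}$ bound in $\tilde x$, which we interpolate with the weighted $L^2$ bound.

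**Proof of Theorem 1.1.** Put $Q=\varepsilon^2m_\varepsilon^{-1}G$. We must solve
$$
\mathcal T(G):=G+\varepsilon^{-4}N(\varepsilon^2m_\varepsilon^{-1}G)=0 .
$$
By Lemma 2.1(iii) and (3.3), $d^2\mathcal T$ is uniformly bounded on bounded subsets of $\mathcal G$. On such sets $\mathcal T$ differs in $C^1$ by $O(\varepsilon^2)$ from $G+\iota^*\nabla F_3(\iota m_\varepsilon^{-1}G)$.

With $\zeta=\operatorname{Re}m_0^{-1}G$, the limiting equation is
$$
G+(\tfrac12+\operatorname{sgn}D_1)\zeta^2=0 .
$$
It is solved by $G_0=-4(\frac12+\operatorname{sgn}D_1)q^2$, for which $\zeta=-2q$. Dominated convergence in Fourier space, followed by interpolation with the bound for the weight $\rho^{3/2}$, shows that $\mathcal T(G_0)\to0$ in $\mathcal G$.

By (3.2), $d\mathcal T(G_0)-1$ converges in norm on $L^2$ to a compact operator. By interpolation the same holds with the weight $\rho$. An element of the kernel of the limit of $d\mathcal T(G_0)$ gives an even solution of $\mathcal H\zeta=0$, and is therefore zero. So $d\mathcal T(G_0)$ is uniformly invertible on the weighted $L^2$ space.

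The restriction of $d\mathcal T(G_0)-1$ to frequencies $|k|\gtrsim1$ is $O(\varepsilon^2)$, and its restriction to the other frequencies maps weighted $L^2$ to weighted $H^4$. Its commutator with $x\cdot\nabla$ is bounded. Hence $d\mathcal T(G_0)$ is uniformly invertible on $\mathcal G$.

The contraction principle gives a solution $G=G_0+o(1)$, unique in a fixed ball. The asymptotic formula follows from $L^2$-convergence and the Hölder bound above. The implicit function theorem gives smooth dependence on $c\in\mathbb R^2$. By local uniqueness, the solutions for other directions are rotations of this one, and $Q$ is even in $x_2$. $\square$

Write
$$
Z_c=\Lambda Q_c,\qquad H_c=E''(Q_c)-c\cdot P'' .
$$
The construction shows that $\langle x\rangle^{1/4}\iota Q_c$ and $\langle x\rangle^{1/4}\iota Z_c$ are smooth functions of $c$ with values in $H^4(\Sigma)$, and that
$$
[\rho^\kappa\iota Q_c]_4+[\rho^\kappa\iota Z_c]_4\lesssim\varepsilon^2 . \tag{3.4}
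$$
By (2.5) and (2.6), $\mathcal V-c\cdot P=\langle E'-c\cdot P',\Lambda u\rangle$. Evaluating this identity and its derivative at $Q$, and using (2.5) again, we find that
$$
\mathcal V(Q)=c\cdot P(Q),\qquad\mathcal V'(Q)-c\cdot P'(Q)=HZ,\qquad\langle P'(Q),Z\rangle=P(Q). \tag{3.5}
$$
From now on $c_\star$ is taken sufficiently close to one.

**Proposition 3.1.** *The map $c\mapsto P(Q_c)$ is a local diffeomorphism. The kernel of $H_c$ is spanned by $\partial_1Q_c$ and $\partial_2Q_c$. There is $C=C(c)$ such that*
$$
\langle H_cw,w\rangle\ge C^{-1}\|w\|^2-C|\langle P'(Q_c),w\rangle|^2-C|\langle\nabla Q_c,w\rangle|^2 . \tag{3.6}
$$

**Proof.** Write $\varepsilon^{-2}H=m_\varepsilon^{1/2}(1+K_\varepsilon)m_\varepsilon^{1/2}$. By (3.2), $K_\varepsilon$ converges in norm to a compact operator. The corresponding limit of the form $\varepsilon^{-2}\langle Hw,w\rangle$ is $\langle\mathcal H\zeta,\zeta\rangle$, where $\zeta=\operatorname{Re}w$.

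So $1+K_\varepsilon$ has one negative eigenvalue away from zero and two eigenvalues near zero, and the rest of its spectrum is positive and bounded away from zero. The two small eigenvalues vanish because $H\nabla Q=0$.

Since $H\partial_{c_1}Q=P_1'(Q)$, the number $\partial_{c_1}P_1(Q_c)=\langle H\partial_{c_1}Q,\partial_{c_1}Q\rangle$ has the sign of $\langle\mathcal H^{-1}q,q\rangle$, which is negative. Thus $\{\langle P_1'(Q),w\rangle=0\}$ is the $H$-orthogonal complement of a negative direction, and (3.6) follows.

Finally, $P(Q_c)$ is a positive multiple of $c$, and its length has a nonzero derivative with respect to $|c|$. $\square$

### 3.2 The linearised flow

Define bounded symmetric operators $B$ and $B_1$ by
$$
B=\mathcal V''(Q)-E'''(Q)[Z,\cdot,\cdot]=\gamma(D)+B_1 .
$$
Differentiating (2.6) twice and using density gives, for all $w,w'\in\mathcal X$,
$$
\frac d{d\sigma}\langle He^{\sigma\Lambda}w,e^{\sigma\Lambda}w'\rangle=\langle(B-c\cdot P'')e^{\sigma\Lambda}w,e^{\sigma\Lambda}w'\rangle . \tag{3.7}
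$$

Each term of $B_1$ has $Q$ or $Z$ as an argument. Cut this argument off at $|\tilde x|\sim A$, move the weight onto $w$, and use (3.4). This gives
$$
|\langle B_1w,w'\rangle|\lesssim\varepsilon^2\big(\|1_{|\tilde x|\le2A}\,\iota w\|_{L^2}+A^{-\kappa}\|w\|\big)\|w'\|,\qquad A\ge1. \tag{3.8}
$$

**Lemma 3.2.** *$B\ge1-K$ for a compact symmetric operator $K$.*

**Proof.** By (3.8), $B_11_{|D|\le1}$ is compact. On frequencies $|k|>1$, the operator $B_1=O(\varepsilon^2)$ is dominated by $\gamma-1\gtrsim1$. $\square$

By (3.6), $H$ becomes positive definite after adding a symmetric finite-rank operator with range in the domain of $J$. Hence $JH$ is a bounded perturbation of an operator which is skew-adjoint for an equivalent inner product, and it generates a $C_0$-group.

This group fixes $\nabla Q$, and it preserves both $\langle Hw,w\rangle$ and the space
$$
\mathcal Y=\{w:\langle P'(Q),w\rangle=0\}\supset\ker H .
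$$
It therefore induces an orthogonal group on the Hilbert space $\mathcal Y/\ker H$ with inner product $\langle H\cdot,\cdot\rangle$.

The next lemma is proved in Appendix A.

**Lemma 3.3.** *Suppose that $\mu\in\mathbb R\setminus\{0\}$ and that $\zeta\in L^2(\mathbb R^2,\mathbb C)$ satisfies*
$$
(k_1^4+k_1^2+k_2^2+\mu k_1)\hat\zeta=6k_1^2\,\widehat{q\zeta}.
$$
*Then $\zeta=0$.*

**Theorem 3.4.** *The induced group has no eigenvalues. Consequently, for each $g\in\mathcal Y$,*
$$
\lim_{\tau\to\infty}\ \sup_{\|w\|\le1}\frac1\tau\int_0^\tau\langle He^{\sigma JH}g,w\rangle^2d\sigma=0 . \tag{3.9}
$$

**Proof.** Since $\nabla Q=-JP'(Q)$, an eigenvalue $i\lambda$ gives $w_1,w_2\in\mathcal Y$, not both in $\ker H$, and $\alpha_1,\alpha_2\in\mathbb R^2$ such that
$$
Jf_1=-\lambda w_2,\qquad Jf_2=\lambda w_1,\qquad f_j=Hw_j+\alpha_j\cdot P'(Q). \tag{3.10}
$$
If $\lambda=0$, then $f_j=0$ and so $\langle Hw_j,w_j\rangle=0$, which is impossible. Suppose then that $\lambda\ne0$ along a sequence $\varepsilon\to0$.

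*A virial identity.* By (2.5) and (3.10), $\langle f_1,e^{\sigma\Lambda}w_1\rangle=\langle f_2,e^{-\sigma\Lambda}w_2\rangle$. Hence $\sum_j\langle f_j,(e^{\sigma\Lambda}-e^{-\sigma\Lambda})w_j\rangle=0$. Divide by $\sigma$ and let $\sigma\to0$. Using (3.7), (2.5) and $w_j\in\mathcal Y$, we obtain
$$
\sum_j\langle(B-c\cdot P'')w_j,w_j\rangle=2\sum_j\alpha_j\cdot\langle P'(Z),w_j\rangle . \tag{3.11}
$$

*Normalisation.* After passing to a subsequence there are two cases.

(a) If $|\lambda|\gtrsim\varepsilon^3$, add elements of $\ker H$ to the $w_j$ to make $\alpha_j=0$.

(b) If $\lambda=o(\varepsilon^3)$, add elements of $\ker H$ to make $w_j\perp\partial_1q,\partial_2q$.

In both cases normalise so that $\sum_j\|m_\varepsilon^{1/2}w_j\|^2=1$. Let $\zeta_j$ be the weak limit of $\operatorname{Re}w_j$; it determines the weak limit of $w_j$.

In case (b), test (3.10) against fixed functions whose spectrum is compact in $\{\tilde k_1>0\}$. The functionals $\varepsilon^{-2}P_1'(Q)$ and $\varepsilon^{-3}P_2'(Q)$ converge to nonzero multiples of $q$ and $\partial_1^{-1}\partial_2q$, which are linearly independent. So the two components of $\alpha_j$ are $O(1)$ and $O(\varepsilon^{-1})$.

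*The limit is not zero.* Suppose that $\zeta_1=\zeta_2=0$. Then (3.2) and (3.8) give $\langle B_1w_j,w_j\rangle=o(\varepsilon^2)$.

The functions $\varepsilon^{-2}Z$ are precompact in $L^2$, since they have the form $m_\varepsilon^{-1}G$ with $\rho G$ bounded. The symbols $m_\varepsilon^{-1/2}k_1/\omega$ and $m_\varepsilon^{-1/2}k_2/(\varepsilon\omega)$ are bounded and converge almost everywhere. Hence the right-hand side of (3.11) is also $o(\varepsilon^2)$.

Since $\gamma-c\cdot k/\omega\ge h$, this contradicts the normalisation.

*The limit is zero.* In case (b), equation (3.10) gives $\mathcal H\zeta_j\in\operatorname{span}\{q,\partial_1^{-1}\partial_2q\}$. Since $w_j\in\mathcal Y$, the function $\zeta_j$ is orthogonal to this span. Thus $\zeta_j=0$ by (3.1).

In case (a), if $|\lambda|/\varepsilon^3\to\infty$, dividing the tested equation by this ratio gives $\zeta_j=0$. Otherwise $\zeta_1+i\zeta_2$ satisfies the equation in Lemma 3.3 with $\mu=2(\beta-\frac13)^{1/2}\lim\lambda/\varepsilon^3\ne0$, and so vanishes. This contradiction proves the first assertion.

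Finally, let $g(\sigma)=e^{\sigma JH}g$. The operator $\tau^{-1}\int_0^\tau g(\sigma)\otimes g(\sigma)\,d\sigma$ on $\mathcal Y/\ker H$ has squared Hilbert-Schmidt norm $\tau^{-2}\iint\langle Hg(\sigma-\sigma'),g\rangle^2$. This tends to zero by Wiener's lemma, which gives (3.9). $\square$

## 4 Positivity of the averaged stress

From now on the initial time is $t=L\gg1$. In this section $u$ is any solution with $\|u\|_3\le M$ and with $[u]$ below a small constant depending only on $\beta$. Other constants may depend on $M$.

### 4.1 Balance laws

Equipartition fails for waves whose length is comparable to $t$, so we remove them. Let $\vartheta$ be a radial cut-off with $0\leq\vartheta\leq1$, equal to one for $|k|\le1$ and to zero for $|k|\ge2$. Put
$$
\vartheta_t=\vartheta(t^{3/4}D),\qquad v=(1-\vartheta_t)u .
$$
Bernstein's inequality gives $[u-v]\lesssim t^{-3/4}$, and Lemma 2.1 gives $|\langle N(u),\xi\rangle|\lesssim[\xi]$. Therefore
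$$
v_t=J(E'(v)+\mathcal F)+t^{-1}u^\circ,\qquad\mathcal F=N(u)-N(v)-\vartheta_tN(u),\qquad\|\mathcal F\|\lesssim t^{-3/4}, \tag{4.1}
$$
where $u^\circ=-\frac34(k\cdot\nabla\vartheta)(t^{3/4}D)u$.

Duhamel's formula similarly gives $\|1_{|D|\le K}(u(t)-e^{(t-L)J}u(L))\|\lesssim tK^2$ for $K\le1$. Define
$$
\mu(t)=\|1_{1/4\le t^{3/4}|D|\le4}\,u(t)\|,\qquad\mu_0=\|1_{|D|\le4L^{-3/4}}\,u(L)\|+L^{-1/4}.
$$
It follows that
$$
\|u-v\|^2+|E(u)-E(v)|+\int\mu(t)^2\,\frac{dt}t\lesssim\mu_0^2, \tag{4.2}
$$
and that $\|u-v\|\to0$ as $t\to\infty$ if $u$ is global.

Call $\varphi(x,t)$ *slow, of size $A$,* if
$$
|\partial_x^\alpha\varphi|+t|\partial_t\partial_x^\alpha\varphi|\le At^{-|\alpha|},\qquad|\alpha|\le4 .
$$
If $\xi\in\mathcal X$ has spectrum in $\{|k|\ge t^{-3/4}\}$, its potential is $O(t^{3/4}\|\xi\|)$ in $L^2(\Sigma)$. Moving $\varphi$ past $\Pi$ then gives
$$
\|\iota(\varphi\xi)-\varphi\,\iota\xi\|_{L^2}\lesssim At^{-1/4}\|\xi\| . \tag{4.3}
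$$

**Lemma 4.1.** *Let $\mathbf a$ and $\varphi$ be slow, of size $A$, and let $m\in\{1,r\}$.*

*(i) There is a density $p^\circ$ with $\|p^\circ\|_{L^1}\lesssim1$ and $|\int\mathbf a\cdot p^\circ|\lesssim A(\mu^2+t^{-1/4})$ such that*
$$
\frac d{dt}\int\mathbf a\cdot p(v)=\int\big(D\mathbf a:S(v)+\mathbf a_t\cdot p(v)+t^{-1}\mathbf a\cdot p^\circ\big)+O(At^{-3/2}).
$$

*(ii) $\int\varphi\,g_m(v)=\dot I+O(At^{-1/4})$ for a function $I=O(At^{3/4})$.*

*(iii) $e(u)_t+\operatorname{div}\mathbf j=0$, where $\|\mathbf j\|_{L^1(\Omega)}\lesssim\|e(u)\|_{L^1(\Omega)}^{1/2}$ for each measurable $\Omega\subset\mathbb R^2$.*

**Proof.** (i) The derivative equals $\int\mathbf a_t\cdot p+\langle J^{-1}v_t,\mathbf a\star v\rangle$. Insert (4.1) and (2.3).

The term containing $u^\circ$ gives $p^\circ=dp(v)u^\circ$. The bound for $\int\mathbf a\cdot p^\circ$ follows by commuting $\mathbf a$ with a smooth projection onto the spectrum of $u^\circ$.

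The term containing $\mathcal F$ is
$$
\big(\langle N(u),\mathbf a\star u\rangle-\langle N(v),\mathbf a\star v\rangle\big)-\langle N(u),\mathbf a\star(u-v)+\vartheta_t(\mathbf a\star v)\rangle .
$$
By (2.3) and its quadratic part, the bracket is $O(At^{-1}[u-v]+At^{-2})$. Both $\mathbf a\star(u-v)$ and $\vartheta_t(\mathbf a\star v)$ are $O(At^{-3/2})$ in the norm $[\cdot]$: a derivative at low frequency and Bernstein's inequality each give a factor $t^{-3/4}$.

(ii) Write $v=(\eta,\Phi)$ and take $I=\int\varphi\,\eta\,m(D)\Phi$. By (4.1),
$$
\dot I=\big\langle E'(v),\big(-m(D)(\varphi\eta),\ \varphi\,m(D)\Phi\big)\big\rangle+O(At^{-1/4}).
$$
Extend the second component by $\varphi\,m(D)\Psi$. Since $\|\Psi\|_{L^2(\Sigma)}\lesssim t^{3/4}$, the resulting variation of $U$ is $\varphi\,m(D)(U-2U^\flat)+O(At^{-1/4})$ in $L^2$.

(iii) Since $\langle E'(u),\varphi u_t\rangle=0$ for every $\varphi$, the flux is $\mathbf j=-\int_0^1(\eta_tF_{U_2}+\Psi_tF_{U_3})\,dy$. The functions $\eta_t$ and $\Psi_t$ are bounded in $L^2$, and $e\sim\int_0^1|U|^2dy$. $\square$

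### 4.2 The positivity theorem

**Theorem 4.2.** *Let $\mathbf M(s)$, $s\in\mathbb R^2$, be a field of positive semidefinite symmetric matrices with $|\mathbf M|+|\nabla\mathbf M|\lesssim\langle s\rangle^{-1}$. Then, for $L\le t_1\le t_2$ in the interval of existence,*
$$
\int_{t_1}^{t_2}\!\!\int\mathbf M(x/t):S(v)\,dx\,\frac{dt}t\ge-Ct_1^{-\kappa}.
$$

The proof uses the following lemma, which is proved in Appendix B.

**Lemma 4.3.** *Let $\Theta$ be a smooth field of symmetric matrices on $[-2,2]^2$ with $\|\Theta\|_{L^1}+\|\operatorname{div}\Theta\|_{L^1}\le A$, where $A\ge1$. Suppose that*
$$
\Theta\ge-\alpha(s)\big(1+(\operatorname{tr}\Theta)_+\big)I,
$$
*where $0\le\alpha\le C_0$ everywhere and $\alpha\le\sigma$ outside a set of measure at most $\sigma$. Then, for $0\le\chi\in C_c^\infty((-1,1)^2)$,*
$$
\int\chi\Theta\ge-C(C_0,\chi)\big(\|\operatorname{div}\Theta\|_{L^1}+A\sigma^{1/3}\big)I .
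$$

**Proof of Theorem 4.2.** It suffices to bound the integral over $[\tau,2\tau]\cap[t_1,t_2]$ from below by $-C\tau^{-\kappa}$. Let $\varrho$ be a small negative power of $\tau$, and put $\ell=\varrho^{1/240}$.

The density $S(v)$ is bounded in $L^1$. At a cost $O(\ell^{1/2})$ we may therefore replace the indicator function of the time interval by a sum of $O(\ell^{-1/2})$ smooth bumps $\varpi$. Each is supported in a subinterval of length $\ell^{1/2}\tau$, with $0\le\varpi\le1$ and $|\varpi'|\lesssim(\ell^{1/2}\tau)^{-1}$. We show that each bump contributes at least $-C\ell$.

Take $\psi\in C_c^\infty(B_1)$ with $\int\psi^2=1$, and define
$$
\bar f(s)=\frac1\tau\iint\varpi(t)\,\varrho^{-2}\psi^2\Big(\frac{s-x/\tau}\varrho\Big)f(x,t)\,dx\,dt,\qquad\Theta=\overline{S(v)} .
$$
The weight is slow, of size $\varrho^{-C}$. We fix the exponent in $\varrho$ so small that all the errors $\varrho^{-C}\tau^{-1/4}$ below are at most $\varrho$.

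*Step 1: the divergence.* Apply Lemma 4.1(i) to the weight multiplied by $e_1$ and by $e_2$, and integrate in time. Up to a pointwise error $O(\varrho)$, this identifies $\operatorname{div}\Theta$ with a mollification of $\int(\varpi'p+t^{-1}\varpi p^\circ)\,dt$. Hence
$$
\|\Theta\|_{L^1}+\|\operatorname{div}\Theta\|_{L^1(|s|\le2/\ell)}\lesssim1 . \tag{4.4}
$$

*Step 2: pointwise bounds.* Let $\varphi$ be slow, of size $A$. Lemma 2.1, (4.3), (2.6) and $\gamma\ge1$ give
$$
\int\varphi^2\mathfrak v(v)\ge(\tfrac12-C[v])\|\varphi\,\iota v\|_{L^2}^2-CA^2t^{-1/4}\ge\tfrac14\int_\Sigma\varphi^2|U|^2-CA^2t^{-1/4}.
$$
By Lemma 4.1(ii), $\bar g_1$ and $\bar g_r$ are $O(\varrho)$. Thus $\overline{\int_0^1|U|^2dy}\le4\operatorname{tr}\Theta+C\varrho$, and (2.4) yields
$$
\Theta(s)\ge-C\big(\sup|U|\,(\operatorname{tr}\Theta(s))_++\varrho\big)I . \tag{4.5}
$$
The supremum is taken over the support of the weight.

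*Step 3: the exceptional set.* Let $\tilde\psi\geq0$ be a bump equal to one on $B_2$, and put
$$
\mathcal E(s,t)=\int\tilde\psi\Big(\frac{s-x/\tau}\varrho\Big)e(u)\,dx .
$$
Then $\int\mathcal E\,ds\lesssim\varrho^2$. By Lemma 4.1(iii), $\int|\mathcal E_t|\,ds\lesssim\varrho/\tau$. Therefore $\int\sup_t\mathcal E\,ds\lesssim\varrho$, and the set $\{s:\sup_t\mathcal E>\varrho^{1/2}\}$ has measure $O(\varrho^{1/2})$.

Outside this set, use the local inequality $\|U\|_\infty\lesssim\|U\|_{L^2}^{1/4}\|U\|_{H^2}^{3/4}$ and the bound $[u-v]\lesssim t^{-3/4}$. They show that the supremum in (4.5) is $O(\varrho^{1/16})$.

*Step 4: conclusion.* Take a partition of unity $\chi_i$ subordinate to a lattice of squares $\mathcal Q_i$ of side $4\ell$. Rescale each square which meets $\{|s|\le1/\ell\}$ to $[-2,2]^2$. Lemma 4.3 applies with $A=C\ell^{-2}$ and $\sigma=C\varrho^{1/16}$, and gives
$$
\int\chi_i\Theta\,ds\ge-C\big(\ell\|\operatorname{div}\Theta\|_{L^1(\mathcal Q_i)}+\ell^5\big)I .
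$$
On the corresponding space-time cell, $(\tau/t)\mathbf M(x/t)$ is within $O(\ell^{1/2})$ of a constant matrix $\mathbf M_i\ge0$. On the remaining cells it is $O(\ell)$. Since $\int\varpi\,dt\le\ell^{1/2}\tau$, the contribution of the bump is
$$
\sum_i\mathbf M_i:\int\chi_i\Theta\,ds+O(\ell).
$$
There are $O(\ell^{-4})$ squares, so by (4.4) this is at least $-C\ell$. $\square$

## 5 Conditional orbital and asymptotic stability

We now prove Theorem 1.2, with time shifted so that it starts at $t=L$.

### 5.1 Modulation

Put $\ell_j(t)=Lx_j+(t-L)c_j^0$. By hypothesis, $|\ell_j-\ell_k|\gtrsim t$ for $j\neq k$. Fix $\theta>0$ so small that

- $|\ell_j-\ell_k|\ge10\theta t$ for $j\neq k$;
- $|c_j^0|+4\theta<R$;
- at each $c_j^0$, inequality (3.6) holds with $8\theta$ in place of $C^{-1}$.

Choose slow cut-offs $\chi_j$, equal to one for $|x-\ell_j|\le\theta t$ and to zero for $|x-\ell_j|\ge2\theta t$, such that $\chi_0=(1-\sum_{j\geq1}\chi_j^2)^{1/2}$ is also slow.

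A small number $\nu$ will be fixed next, and after it $\delta_0$ and $L_0$. Until Section 5.4, constants do not depend on $\nu$, $\delta$ or $L$. Put $\delta_1=\delta+L^{-\kappa}$. The weighted bound for $Q_c$ gives $\|1_{|D|\le K}Q_c\|\lesssim K^{1/4}$, so $\mu_0\lesssim\delta_1$ in (4.2).

The implicit function theorem determines $C^1$ curves $X_j$ by the conditions
$$
\langle v,\nabla Q_{c_j^0}(\cdot-X_j)\rangle=0 .
$$
We work on an interval on which
$$
\Big\|v-\sum_jQ_{c_j^0}(\cdot-X_j)\Big\|\le\nu^3,\qquad|X_j-\ell_j|\le\nu t . \tag{5.1}
$$
Using Proposition 3.1, define $c_j(t)$ through the *local momentum*:
$$
P(Q_{c_j(t)})=\int\chi_j^2\,p(v)\,dx . \tag{5.2}
$$
This choice makes $\dot c_j=O(t^{-1})$.

Let $Q_j$, $Z_j$, $H_j$, $B_j$ denote the objects of Section 3 with velocity $c_j(t)$, translated to $X_j(t)$. For a slow function $\chi$ put
$$
w=v-\sum_jQ_j,\qquad w_\chi=\chi\Big(v-\sum_j(1-\vartheta_t)Q_j\Big),\qquad w_j=w_{\chi_j}.
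$$
By (4.3), $\iota w_\chi=\chi\,\iota w+O(t^{-\kappa})$ in $L^2$.

Interpolation with the bound $M$ gives $\|w\|_2+|c_j-c_j^0|\lesssim\nu$. Together with (3.4), this shows that $[u]$ is small, so Section 4 applies. The decay of the lumps gives, for slow $\varphi$,
$$
\|(\varphi-\varphi(X_j))\,\iota Q_j\|_{H^4}+\|(\varphi-\varphi(X_j))\,\iota Z_j\|_{H^4}\lesssim t^{-1/4}. \tag{5.3}
$$

**Lemma 5.1.** *Let $d$ be admissible or equal to $p$. Let $\varphi$ and $\chi$ be slow, with $\chi$ identically zero or identically one on each disc $|x-\ell_j|\le\theta t$. Then*
$$
\begin{aligned}
\int\varphi\chi^2d(v)={}&\sum_{j:\,\chi(X_j)=1}\varphi(X_j)\Big\{\mathcal D(Q_j)+\langle\mathcal D'(Q_j),w\rangle+\tfrac12\langle(\mathcal D''(Q_j)-\mathcal D''(0))w,w\rangle\Big\}\\
&+\tfrac12\langle\mathcal D_\varphi''(0)w_\chi,w_\chi\rangle+O(\nu\|w_\chi\|^2+t^{-\kappa}).
\end{aligned}
$$
*In the terms in braces, and in any form having $Q_j$ or $Z_j$ as an argument, $w$ may be replaced by $w_j$ at a cost $O(t^{-\kappa})$.*

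**Proof.** Expand to second order about $\sum_kQ_k$. In the cubic remainder, move the two factors $\chi$ onto two of the arguments. The remainder is then $O([w]\,\|\chi\iota w\|_{L^2}^2+t^{-1})$.

In the other terms insert $1=\sum_{j\ge0}\chi_j^2$. By (5.3) and Lemma 2.1(ii), the base point may be replaced by $Q_j$ in the piece with weight $\chi_j^2$, $j\ge1$, and by $0$ in the piece with weight $\chi_0^2$.

Now write each derivative at $Q_j$ as its value at $0$ plus a form having $Q_j$ as an argument. In such a form, (5.3) allows every slow weight to be replaced by its value at $X_j$. This proves both assertions. $\square$

Because $Q_c(-x)=\overline{Q_c(x)}$, we have $\langle Q_c,\nabla Q_{c'}\rangle=0$ for all $c,c'$. The definition of $X_j$, and Lemma 5.1 applied to (5.2), therefore give
$$
\langle w_j,\nabla Q_{c_j^0}(\cdot-X_j)\rangle=O(t^{-\kappa}),\qquad\langle P'(Q_j),w_j\rangle=-P(w_j)+O(\nu\|w_j\|^2+t^{-\kappa}). \tag{5.4}
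$$

Differentiating the definition of $X_j$ by means of (4.1) gives
$$
\langle E'(v)-\dot X_j\cdot P'(v),J\nabla Q_{c_j^0}(\cdot-X_j)\rangle=O(t^{-\kappa}).
$$
Expand this about $Q_j$, and differentiate (5.2) using Lemma 4.1(i). For any $\chi$ as in Lemma 5.1 which equals one on $\operatorname{supp}\chi_j$, we obtain
$$
|\dot X_j-c_j|\lesssim\|w_j\|+t^{-\kappa},\qquad t|\dot c_j|\lesssim\|w_\chi\|^2+\mu^2+t^{-\kappa}. \tag{5.5}
$$

Next let $\chi$ equal one on every $\operatorname{supp}\chi_j$, $j\geq1$. Apply Lemma 5.1 to $e$, and use $E'(Q_j)=c_j\cdot P'(Q_j)$ and (5.4). This gives
$$
\int\chi^2e(v)-\sum_jE(Q_j)=\tfrac12\sum_j\langle H_jw_j,w_j\rangle+\tfrac12\|w_{\chi\chi_0}\|^2+O(\nu\|w_\chi\|^2+t^{-\kappa}). \tag{5.6}
$$
By (3.6) and (5.4),
$$
\tfrac12\langle H_jw_j,w_j\rangle\ge3\theta\|w_j\|^2-Ct^{-\kappa}. \tag{5.7}
$$
So the left-hand side of (5.6) is comparable to $\|w_\chi\|^2$, up to $O(t^{-\kappa})$.

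### 5.2 Compact terms are small on average

**Lemma 5.2.** *Let $f\in\mathcal X$ and $\epsilon>0$. If $\nu$ is sufficiently small, then*
$$
\int_{t_1}^{t_2}\langle f(\cdot-X_j),w_j\rangle^2\,\frac{dt}t\le\epsilon\int_{t_1}^{t_2}\|w_j\|^2\,\frac{dt}t+Ct_1^{-\kappa}.
$$

**Proof.** Work in the frame centred at $X_j(t)$, and let $Q$, $H$, $\mathcal Y$ refer to the velocity $c_j^0$. Since $H\partial_cQ=P'(Q)$, Proposition 3.1 allows us to write
$$
f=Hg+\alpha\cdot P'(Q)+\alpha'\cdot\nabla Q,\qquad g\in\mathcal Y .
$$
By (5.4), the last two terms contribute $O(\nu\|w_j\|+t^{-\kappa})$ to the pairing with $w_j$. By density we may assume that $g$ lies in the domain of $JH$. Choose $\tau$ so that the supremum in (3.9) is at most $\epsilon/100$.

For $0\le\sigma\le\tau$ put $f_\sigma=He^{\sigma JH}g$ and $\xi=Jf_\sigma$. Then $\xi$ is bounded in $\mathcal Y$, and its $\Phi$-component is bounded in $L^2$. Hence $\iota(\chi_j\xi)=\chi_j\iota\xi+O(t^{-1})$.

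We have $\langle f_\sigma,\chi_jv\rangle=-\langle\chi_j\xi,J^{-1}v\rangle$. For fixed $\sigma$, equations (4.1), (5.3) and (5.5) therefore give
$$
\begin{aligned}
\frac d{dt}\langle f_\sigma,w_j\rangle&=-\langle E'(v)-\dot X_j\cdot P'(v),\chi_j\xi\rangle+O(t^{-\kappa})\\
&=-\langle Hw_j,\xi\rangle+(\dot X_j-c_j)\cdot\langle P'(Q),\xi\rangle+O(\nu\|w_j\|+t^{-\kappa}).
\end{aligned}
$$
The second line follows by expanding about $Q_j$ and moving $\chi_j$ onto $w$. Its middle term vanishes because $\xi\in\mathcal Y$.

Since $\partial_\sigma f_\sigma=H\xi$, we conclude that
$$
|\langle Hg,w_j(t-\sigma)\rangle-\langle f_\sigma,w_j(t)\rangle|\le C_\tau\Big(\nu\int_{t-\tau}^t\|w_j\|+t^{-\kappa}\Big).
$$
Square this inequality, average over $\sigma$, use (3.9), and integrate with respect to $dt/t$. The ends of the interval and the shift in $t$ cost $O(\tau/t_1)$. $\square$

### 5.3 The monotonicity formula

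Fix $R<R_1<R_2<1$. Let $\chi(s)$ be radial and nonincreasing, equal to one for $|s|\le R_1$ and to zero for $|s|\ge R_2$. Put
$$
\mathbf a_0(s)=\frac s{|s|}\int_0^{|s|}\chi^2 .
$$
Then $|\mathbf a_0|\le R_2$ and
$$
D\mathbf a_0=\chi^2I+\mathbf M,\qquad\mathbf M=\Big(\frac{|\mathbf a_0|}{|s|}-\chi^2\Big)\Big(I-\frac{s\otimes s}{|s|^2}\Big)\ge0,\qquad\mathbf Ms=0 .
$$
Below, $\chi$ stands for $\chi(x/t)$.

For $t\ge L/\nu$ we have $|X_j/t-c_j^0|\lesssim\nu$ and $\operatorname{supp}\chi_j\subset\{|x|<Rt\}$. For such $t$ define
$$
\mathbf a=\mathbf a_0(x/t)-\sum_j(X_j/t-c_j^0)\chi_j^2,
$$
so that $\mathbf a(X_j)=c_j^0$.

**Proposition 5.3.** *If $\nu$ is sufficiently small and $L/\nu\le t_1\le t_2$, then*
$$
\Big[\int\mathbf a\cdot p(v)\Big]_{t_1}^{t_2}\ge\frac{1-R_2}8\int_{t_1}^{t_2}\|w_\chi\|^2\,\frac{dt}t-C\delta_1^2 .
$$

**Proof.** Write $\equiv$ for equality modulo $O(\nu\|w_\chi\|^2+\mu^2+t^{-\kappa})$ and modulo time derivatives of functions of size $O(t^{3/4})$. Set
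$$
\mathcal W=t\frac d{dt}\int\mathbf a\cdot p(v)-\int\mathbf M(x/t):S(v).
$$
By Lemma 4.1(i), (ii), together with (5.2) and (5.5),
$$
\mathcal W\equiv\int\chi^2\Big(\mathfrak v(v)-\frac xt\cdot p(v)\Big)-\sum_j\Big(\dot X_j-\frac{X_j}t\Big)\cdot P(Q_j).
$$

Expand this by Lemma 5.1. In the term $(X_j/t)\cdot\langle P'(Q_j),w\rangle$ we may replace $X_j/t$ by $c_j$, because of (5.4). Using (3.5), we obtain
$$
\begin{aligned}
\mathcal W\equiv{}&\tfrac12\langle\gamma(D)w_\chi,w_\chi\rangle-\int\frac xt\cdot p(w_\chi)\\
&+\sum_j\Big\{\langle H_jZ_j,w\rangle-(\dot X_j-c_j)\cdot P(Q_j)+\tfrac12\langle(\mathcal V''(Q_j)-\gamma(D))w,w\rangle\Big\}.
\end{aligned}
$$

To remove the terms which are linear in $w$, consider $\langle Z_j,J^{-1}v\rangle=O(t^{3/4})$. By (4.1) and $\dot c_j=O(t^{-1})$, its derivative is $\langle E'(v)-\dot X_j\cdot P'(v),Z_j\rangle+O(t^{-1/4})$. Expanding about $Q_j$ and using (3.5) gives
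$$
0\equiv\langle H_jZ_j,w\rangle+\tfrac12E'''(Q_j)[Z_j,w,w]-(\dot X_j-c_j)\cdot\big(P(Q_j)+\langle P'(Z_j),w\rangle\big).
$$

Subtract these relations, and split the first quadratic term by moving the weights in $1=\sum_{j\ge0}\chi_j^2$. The result is
$$
\begin{aligned}
\mathcal W\equiv{}&\tfrac12\sum_j\langle B_jw_j,w_j\rangle+\tfrac12\langle\gamma(D)w_{\chi\chi_0},w_{\chi\chi_0}\rangle-\int\frac xt\cdot p(w_\chi)\\
&+\sum_j(\dot X_j-c_j)\cdot\langle P'(Z_j),w_j\rangle .
\end{aligned}
$$

In $B_j$ and $Z_j$ we may freeze the velocity at $c_j^0$. Apply Lemma 3.2, approximating its compact operator by one of finite rank. Bound the momentum term by (2.2), and the last term by (5.5) and Young's inequality. The right-hand side is then at least
$$
\frac{1-R_2}4\|w_\chi\|^2-\sum_{i,j}\langle f_{ij}(\cdot-X_j),w_j\rangle^2-Ct^{-\kappa}
$$
for finitely many fixed $f_{ij}\in\mathcal X$.

Now integrate with respect to $dt/t$. The finite-rank terms are absorbed by Lemma 5.2, and the term containing $\mathbf M$ is bounded below by Theorem 4.2. The term $\mu^2$ is controlled by (4.2). The time derivatives contribute $O(t_1^{-1/4})$ after an integration by parts. $\square$

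### 5.4 Proof of Theorem 1.2

We fix $\nu$ sufficiently small. Put
$$
\mathcal S(t)=\int_L^t\big(1_{t'\le L/\nu}\|w\|^2+1_{t'>L/\nu}\|w_\chi\|^2\big)\frac{dt'}{t'} .
$$
At $t=L$ we have $\|w\|+|c_j-c_j^0|+|X_j-Lx_j|\lesssim\delta_1$. By (5.5) and (4.2),
$$
|c_j(t)-c_j(L)|\le\int_L^t|\dot c_j|\lesssim\mathcal S(t)+\delta_1^2,\qquad\text{hence}\qquad|c_j(t)-c_j^0|^2\lesssim\nu\,\mathcal S(t)+\delta_1^2 . \tag{5.8}
$$

**Part (i).** For $t\le L/\nu$, use (5.6) with the weight $1$, conservation of $E(u)$, (4.2) and (5.8). They give $\|w\|^2\lesssim\delta_1^2+\mathcal S$. By Gronwall's inequality,
$$
\|w(t)\|^2+\mathcal S(t)\le C_\nu\delta_1^2 . \tag{5.9}
$$

For $t\ge L/\nu$ consider
$$
\mathcal L(t)=E(v)-\int\mathbf a\cdot p(v)-\sum_j(E-c_j^0\cdot P)(Q_{c_j^0}).
$$
Since $Q_{c_j^0}$ is a critical point of $E-c_j^0\cdot P$, equation (5.2) gives
$$
\mathcal L=E(v)-\sum_jE(Q_j)-\int\Big(\mathbf a-\sum_jc_j^0\chi_j^2\Big)\cdot p(v)+O\Big(\sum_j|c_j-c_j^0|^2\Big).
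$$
The weight in the integral vanishes at every $X_j$. By Lemma 5.1, the integral equals
$$
\sum_j\int(\mathbf a-c_j^0)\cdot p(w_j)+\int\mathbf a\cdot p(w_{\chi_0})+O(\nu\|w\|^2+t^{-\kappa}).
$$
We have $|\mathbf a-c_j^0|\le3\theta$ on $\operatorname{supp}\chi_j$, and $|\mathbf a|\le R_2<1$ everywhere. So (2.2), (5.6) and (5.7) show that $\mathcal L$ is comparable to $\|w\|^2$, up to $O(\sum_j|c_j-c_j^0|^2+t^{-\kappa})$.

On the other hand, Proposition 5.3 and (4.2) give
$$
\mathcal L(t)+\tfrac18(1-R_2)\big(\mathcal S(t)-\mathcal S(L/\nu)\big)\le\mathcal L(L/\nu)+C\delta_1^2 .
$$
With (5.8) it follows that $\|w\|^2+\mathcal S\le C_\nu\delta_1^2+C\nu\mathcal S$. Thus (5.9) holds on the whole interval.

By (5.8) and (5.5), $|c_j-c_j^0|+|\dot X_j-c_j^0|\le C_\nu\delta_1$. For small $\delta_0$ and large $L_0$ these bounds improve (5.1) strictly. By continuity, (5.1) holds throughout the interval of existence. Since $\|u-v\|\lesssim\delta_1$, part (i) follows.

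**Part (ii).** By (5.9), $\mathcal S(\infty)<\infty$. Hence (5.8) shows that $c_j(t)$ has a limit $c_j^+$.

Let $\chi_R$ be a smooth function of $x/t$, equal to one for $|x|\le Rt$ and supported in $|x|<R_1t$. Put $E_R(t)=\int\chi_R^2e(u)$. The lumps carry energy $o(1)$ on $\operatorname{supp}\nabla\chi_R$, so Lemma 4.1(iii) gives
$$
t|\dot E_R|\lesssim\|w_\chi\|+o(1)\qquad(t\to\infty).
$$
Since $\int_\tau^{2\tau}\|w_\chi\|^2dt/t\to0$, the oscillation of $E_R$ over $[\tau,2\tau]$ tends to zero.

Moreover, $\sum_jE(Q_j)$ converges and $\|u-v\|\to0$. The oscillation over $[\tau,2\tau]$ of
$$
\int\chi_R^2e(v)-\sum_jE(Q_j)
$$
therefore also tends to zero. By (5.6), this quantity is comparable to $\|w_{\chi_R}\|^2$ up to $o(1)$. Each interval $[\tau,2\tau]$ contains a time at which $\|w_\chi\|=o(1)$.

It follows that $\|w_{\chi_R}(t)\|\to0$ as $t\to\infty$. Then (5.5) gives $\dot X_j\to c_j^+$. Since $Q_{c_j(t)}\to Q_{c_j^+}$ and $u-v\to0$ in $\mathcal X$, part (ii) follows. $\square$

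## Appendix A: Proof of Lemma 3.3

Put $a(k)=k_1^4+k_1^2+k_2^2+\mu k_1$. This function is strictly convex and has a negative minimum. So $\Omega=\{a<0\}$ is bounded by a smooth closed curve $\Gamma$, on which $\nabla a\ne0$.

*Step 1: decay.* We use Agmon's bootstrap [1]. Suppose that $b=\widehat{q\zeta}\in H^n$. This holds for $n=2$, since $q=O(|x|^{-2})$.

The function $b$ is continuous and $k_1^2b/a\in L^2$, so $b$ vanishes on $\Gamma$. Hardy's inequality then shows that $b/a$ and $\hat\zeta=6k_1^2b/a$ lie in $H^{n-1}$. Hence $b\in H^{n+1}$.

Thus $\hat g:=-6b/a$ lies in $H^\infty$, and
$$
\zeta=\partial_1^2g,\qquad\mathcal P(\partial)g+6q\,\partial_1^2g=0,\qquad\text{where }\mathcal P(ik)=a(k).
$$

*Step 2: an elliptic equation in Fourier space.* Let $\tau=3+|x|^2$ and $f=\tau g$. In Hirota's notation (see [14, §2]), $(D_1^4-D_1^2-D_2^2)\tau\cdot\tau=0$. Consequently
$$
\mathcal P(D)f\cdot\tau=\tau^2\big(\mathcal P(\partial)g+6q\,\partial_1^2g\big)=0 .
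$$
Because $\tau$ is quadratic, this says that
$$
\tau\,\mathcal P(\partial)f-2x\cdot(\nabla\mathcal P)(\partial)f+(\Delta\mathcal P)(\partial)f=0 .
$$
Its Fourier transform is a second-order equation for the smooth function $\hat f$:
$$
a\,\Delta\hat f+4\nabla a\cdot\nabla\hat f+(4\Delta a-3a)\hat f=0 . \tag{A.1}
$$
Equivalently, $Y=a^2\hat f$ satisfies
$$
-\Delta Y+\Big(3-\frac{2\Delta a}a+\frac{2|\nabla a|^2}{a^2}\Big)Y=0\qquad\text{off }\Gamma .
$$
In $\Omega$ the potential is positive, since $\Delta a>0>a$. Also $Y=0$ on $\Gamma$. By the maximum principle, $\hat f=0$ in $\Omega$. In particular, $\hat f$ vanishes to infinite order on $\Gamma$.

*Step 3: unique continuation.* Outside $\Omega$ and near $\Gamma$, use arclength $\sigma$ and the distance $d$ to $\Gamma$ as coordinates. Equation (A.1) becomes
$$
\hat f_{dd}+\frac4d\hat f_d+\mathfrak g\,\hat f_{\sigma\sigma}+\mathbf b\cdot\nabla\hat f+\frac{b_0}d\hat f=0,
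$$
where $\mathfrak g>0$, $\mathbf b$ and $b_0$ are smooth up to $d=0$. The substitution $\hat f=e^{-b_0(\sigma,0)d/4}\tilde f$ removes the singularity of the last coefficient.

The operator $\partial_d^2+4d^{-1}\partial_d$ is the radial Laplacian in $\mathbb R^5$. So the smooth function $\tilde f(\sigma,|\xi|)$, $\xi\in\mathbb R^5$, solves a uniformly elliptic equation with real Lipschitz principal coefficients and bounded lower-order coefficients. It vanishes to infinite order at $\xi=0$.

By strong unique continuation for such equations [12, Theorem 17.2.6], it vanishes near $\xi=0$. Equation (A.1) is elliptic with analytic coefficients in the connected set $\{a>0\}$, so $\hat f=0$ everywhere. Hence $\zeta=0$. $\square$

## Appendix B: Proof of Lemma 4.3

After dividing $\Theta$ by $A$, we may assume that $A=1$. We may also assume that $\sigma$ is small. Let $\mathcal B$ be the exceptional set.

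*Step 1: removing the divergence.* Write $\operatorname{div}\Theta=(f_1,f_2)$. Add to $\Theta$ the diagonal matrix with entries
$$
\int_{-2}^2|f_i|\,ds_i-\int_{-2}^{s_i}f_i\,ds_i\ \ge0,\qquad i=1,2 .
$$
Its $L^1$-norm is $O(\|\operatorname{div}\Theta\|_{L^1})$. The sum is divergence-free and satisfies the same pointwise inequality.

The sum is therefore the cofactor matrix of $D^2\mathcal A$ for some $\mathcal A\in C^2$, its Airy function. The two matrices have the same eigenvalues. It suffices to prove that $\int\chi D^2\mathcal A\ge-C\sigma^{1/3}I$.

Since $W^{2,1}\subset L^\infty$ in two dimensions, we may subtract an affine function to obtain $\|\mathcal A\|_\infty+\|\mathcal A\|_{W^{2,1}}\lesssim1$.

*Step 2: the sup-convolution.* For $\lambda\gg1$ and $s\in[-1,1]^2$, let
$$
\mathcal A^\lambda(s)=\max_{s'\in[-2,2]^2}\Big(\mathcal A(s')-\frac\lambda2|s-s'|^2\Big).
$$
Every maximiser $s'$ lies within $r_\lambda=C\lambda^{-1/2}$ of $s$. We have
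$$
\operatorname*{osc}_{B_{r_\lambda}(s)}\mathcal A\lesssim\int_{B_{r_\lambda}(s)}\big(r_\lambda^{-1}|\nabla\mathcal A|+|D^2\mathcal A|\big),
$$
and integrating over $s$ gives $\|\mathcal A^\lambda-\mathcal A\|_{L^1}\lesssim\lambda^{-1/2}$.

*Step 3: the contact set.* At a maximiser, $s=s'-\lambda^{-1}\nabla\mathcal A(s')$ and $D^2\mathcal A(s')\le\lambda I$. The hypothesis then gives
$$
D^2\mathcal A(s')\ge-3\lambda\,\alpha(s')I .
$$
Thus the map $s'\mapsto s'-\lambda^{-1}\nabla\mathcal A(s')$ has bounded Jacobian on the set of maximisers. By the area formula, the points $s$ with a maximiser in $\mathcal B$ form a set of measure $O(\sigma)$.

The function $\mathcal A^\lambda+\frac\lambda2|s|^2$ is convex. So the singular part of $D^2\mathcal A^\lambda$ is nonnegative, and its density is at least $-\lambda I$.

A translate of $\mathcal A$ touches $\mathcal A^\lambda$ from below at $s$. At almost every $s$ with a maximiser outside $\mathcal B$, the density is therefore at least $D^2\mathcal A(s')\ge-3\sigma\lambda I$.

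Hence $\int\chi D^2\mathcal A^\lambda\ge-C\sigma\lambda I$. Integrating by parts and using Step 2,
$$
\int\chi D^2\mathcal A\ge-C(\sigma\lambda+\lambda^{-1/2})I .
$$
Take $\lambda=\sigma^{-2/3}$. $\square$
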